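# Gluing, a universal dg algebra, and a counterexample to the Gorenstein symmetry conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field we construct a finite-dimensional algebra whose self-injective dimension is finite on exactly one side. We also construct a smooth projective variety whose derived category has an infinite strictly increasing chain of admissible subcategories. Both results come from a universal dg algebra built by gluing.

## Introduction

Chen and Le [CL] study a pullback ring by embedding its derived category into that of a triangular matrix ring, whose objects are triples. We ask how much a *fixed* algebra built by such gluings can contain. It can contain enough to reproduce itself, and this disproves two conjectures.

The Gorenstein symmetry conjecture ([AR], [ARS, Conjecture 13]) says that an Artin algebra of finite self-injective dimension on one side has finite self-injective dimension on the other.

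**Theorem A.** *Over every field there is a finite-dimensional algebra $A$ with $\operatorname{id}A_A<\infty$ and $\operatorname{id}{}_AA=\infty$.*

Kuznetsov's Noetherian conjecture ([Ku, §9], [CS, Conjecture 6.8]) says that increasing chains of admissible subcategories in the derived category of a smooth projective variety stabilize.

**Theorem B.** *There is a smooth complex projective variety whose bounded derived category contains infinitely many nonzero, mutually orthogonal admissible subcategories. In particular, the Noetherian conjecture is false.*

The main tool is the following theorem. A cell algebra is a dg path algebra of a finite quiver, and it is balanced if its Euler form vanishes (see §1).

**Theorem C.** *Let $k=\mathbb Q$ or $\mathbb F_p(t)$, and let $d\ge 11$. There is a balanced cell algebra $U$ of dimension $\le d$ with the following property. If $S$ is any balanced cell algebra of dimension $\le d$, and $X_1,\dots,X_m$ are pairwise non-isomorphic one-dimensional representations of $S$, then $\operatorname{thick}(X_1,\dots,X_m)$ embeds fully faithfully in $D_{fd}(U)$.*

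The point is that $U$ belongs to the class for which it is universal.

**Previous results.** Gorenstein symmetry holds when the finitistic dimensions are finite [AR] and for virtually Gorenstein algebras [Be]. The finitistic dimension, Nakayama and Wakamatsu tilting conjectures were recently disproved [O1, O2], but those results do not decide Gorenstein symmetry. Shaul [Sh] showed that symmetry can fail for two-sided noetherian rings; his example is not artinian.

The preprint [Li] claims a proof of the conjecture. It relies on its Corollary 2.5, which says that a simple summand of an $\mathcal X$-filtered module is a summand of a member of $\mathcal X$. This is false for $\Lambda=k[x]/(x^3)$ and $\mathcal X=\{\Lambda,k[x]/(x^2)\}$, since $k\oplus\Lambda$ is a self-extension of $k[x]/(x^2)$.

On the geometric side, Krah [Kr] found a phantom on a rational surface. Ma, Xiong and Yang [MXY] found infinitely many phantoms on one surface, which does not by itself give a chain.

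**Borrowed ideas.** Lemma 1 is a dg form of the homogenization in [NRS]. The control of dimension in §§4–5 is in the spirit of Wall's finiteness theory; compare [Ef]. Trivial extensions are used for counterexamples in [O1] and [Sh]. Storing a complex as a module over a radical-square-zero chain is a device of [O1]. The calculation in Proposition 11 is a case of the formulas of [MY].

## 1. Preliminaries

Unless stated otherwise, $k=\mathbb Q$ or $\mathbb F_p(t)$. In the first case put $t=2$ and $\mathcal O=\mathbb Z$, with the usual absolute value. In the second put $\mathcal O=\mathbb F_p[t]$ and $|f|=2^{\deg f}$. Bounded subsets of $\mathcal O$ are finite. Every $x\in k$ has an integer part $[x]\in\mathcal O$ with $|x-[x]|<1$, chosen so that $[x]=0$ when $|x|<1$.

Algebras and modules are graded homologically, and RHom complexes cohomologically. Our dg algebras live in degrees $\ge0$ and have a finite set of vertices. We regard them as dg categories, and morphisms are dg functors. Modules are left modules, and functors between derived categories are given by bimodules.

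We write $D_{fd}(A)$ for the derived category of dg modules with finite-dimensional total homology. A *representation* is a finite-dimensional $H_0A$-module. A representation $E$ is *exceptional* if $\operatorname{RHom}(E,E)=k$.

A *cell algebra* $A$ is the path algebra of a finite, nonnegatively graded quiver, with a differential $\partial$. Vertices are $0$-cells, and arrows of degree $q-1$ are $q$-cells. The *dimension* of $A$ is the largest dimension of a cell. The *$q$-skeleton* is generated by the cells of dimension $\le q$. If $I$ is the vertex set, the *Euler form* is
$$\chi_A=\sum_{\text{cells }x:a\to b}(-1)^{\dim x}\,a\otimes b\in\mathbb Z^I\otimes\mathbb Z^I .$$
We call $A$ *balanced* if $\chi_A=0$.

A dg algebra $C$ is *directed* if it is finite-dimensional and, for some ordering of the vertices, $e_aCe_a=k$ and $e_bCe_a=0$ for $b<a$.

We use the following standard facts.

**(F1)** A cell algebra has a bimodule resolution with one generator in degree $q$ for each $q$-cell. Thus, for representations $X,Y$, the complex $\operatorname{RHom}_A(X,Y)$ is computed by
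$$\mathcal C^q_A(X,Y)=\bigoplus_{q\text{-cells }a\to b}\operatorname{Hom}_k(X_a,Y_b).$$
In degree $0$ the differential is $(\delta g)_x=Y(x)g-gX(x)$. In higher degrees it is the linearization of $\partial$. For dg modules one takes the corresponding total complex.

**(F2)** Cell attachments and finite semifree modules lift along quasi-isomorphisms, with the same lists of generators, up to quasi-isomorphism. Adding a *trivial pair* of cells $x,x'$ with $\partial x'=x$ does not change the quasi-isomorphism type.

**(F3)** A directed algebra $C$ has a directed minimal cell model, whose $q$-cells form a basis of $\operatorname{Tor}^C_q(k^I,k^I)$. It is smooth and proper. So $D_{fd}(C)=\operatorname{per}C$, and functors between such categories have both adjoints.

**(F4)** Let $N$ be a finite semifree bimodule over a cell algebra $A$, generated in degrees $\ge0$. The tensor algebra $T_AN$ is a cell algebra, with one new $(q+1)$-cell for each generator of degree $q$. Restriction along $T_AN\to A$ gives
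$$\operatorname{RHom}_{T_AN}(X,Y)=\operatorname{RHom}_A(X,Y)\oplus\operatorname{RHom}_A(N\otimes_AX,Y)[-1].$$

**(F5)** Let $\Theta$ be a $C$-$R$-bimodule, and write $\Theta X=\Theta\otimes_R^{\mathbf L}X$. The *gluing of $R$ to $C$ along $\Theta$* is $\begin{pmatrix}R&0\\ \Theta&C\end{pmatrix}$. Its modules are triples $(X,Y,\Theta X\to Y)$. The RHom between two triples is the homotopy pullback of
$$\operatorname{RHom}_R(X,X')\longrightarrow\operatorname{RHom}_C(\Theta X,Y')\longleftarrow\operatorname{RHom}_C(Y,Y').$$

Let $A$ be a cell algebra. Give its arrows positive integer weights $w(x)$ so that every path in $\partial x$ has weight $\le w(x)$. Vertices have weight $0$. For $L\ge\max w(x)$, the *window* $A_L$ is the directed algebra with vertices $(a,i)$, $0\le i\le L$. Its morphisms $(a,i)\to(b,j)$ are spanned by the paths $a\to b$ of weight $\le j-i$.

**Lemma 1.** *Restriction along $A_L\to A$ is fully faithful on derived categories. The minimal model of $A_L$ has dimension at most $\dim A+1$.*

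*Proof.* The window of $k^I$ is a disjoint union of quivers $0\to\dots\to L$. As a graded algebra, $A_L$ is the tensor algebra over this subalgebra of the bimodule spanned by the copies of the arrows. This bimodule is projective on both sides.

Hence $\operatorname{RHom}_{A_L}(X,Y)$ has a finite filtration with one piece for each cell $x:a\to b$. The piece is the RHom between $i\mapsto X_{a,i}$ and $i\mapsto Y_{b,i+w(x)}$ over the quiver $0\to\dots\to L-w(x)$, shifted by $\dim x$.

If $X,Y$ are restricted from $A$, both diagrams are constant, and we recover the term for $x$ in (F1). If $X,Y$ are simple, the piece lies in degrees $\dim x$ and $\dim x+1$. ∎

## 2. Encoding modules by exceptional representations

Let $\mathcal M_b(C)$ be the class of finite semifree $C$-modules with generators in degrees $0,\dots,b$.

**Proposition 2.** *Let $C$ be directed and $b\ge0$. There are a directed algebra $R$ in degree $0$ and a finite-dimensional $C$-$R$-bimodule $\Theta$ in degrees $\ge0$ such that every $M\in\mathcal M_b(C)$ is quasi-isomorphic to $\Theta E$ for some exceptional representation $E$ of $R$.*

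*If $b=1$ and $C$ is an ordinary path algebra with no paths of length two, the gluing of $R$ to $C$ has a minimal model of dimension $\le10$.*

*Proof.* A *box* is a product $\prod_{i=1}^n[0,N_i]$ with its cubical cells. A *diagram* $\mathcal G$ on a box assigns to each cell a finite semifree $C$-module, with an ordered basis of generators in degrees $\ge0$. It also assigns strictly compatible chain maps from each cell to its faces. Let
$$|\mathcal G|=\bigoplus_\sigma\mathcal G(\sigma)[\dim\sigma]$$
be its cellular chain complex. A family of diagrams has *finite type* if only finitely many based modules and matrices occur in the whole family.

**Step 1.** *There is a family of finite type, on boxes of dimension $b+1$, such that every $M\in\mathcal M_b(C)$ is quasi-isomorphic to some $|\mathcal G|$. Each diagram vanishes at the origin.*

We use induction, starting from $b=-1$ and $M=0$. Write
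$$M=\operatorname{cone}(M'\to P_1\oplus\dots\oplus P_r),$$
where $M'\in\mathcal M_{b-1}(C)$ and each $P_i$ has the form $Ce_a$. By induction $M'\simeq|\mathcal G'|$.

Replace $\mathcal G'$ by its bar resolution
$$K(\sigma)=\bigoplus_{\sigma_q\supsetneq\dots\supsetneq\sigma_0\supseteq\sigma}\mathcal G'(\sigma_q)[q].$$
These diagrams again have finite type, and their face maps are inclusions of bases. The diagram $K$ is an iterated extension of constant diagrams on closed cells. So the augmentation $|K|\to\operatorname{colim}K$ is a quasi-isomorphism, and $\operatorname{colim}K$ is a semifree model of $M'$.

Represent $M'\to P_i$ by a chain map $z_i:\operatorname{colim}K\to P_i$. Fix a homogeneous basis of $C$ compatible with the vertices. After rescaling, $z_i$ has coordinates in $\mathcal O$. Regard $P_i$ as a constant diagram, and place the following zigzag along a new coordinate direction:
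$$0\leftarrow K\xrightarrow{(1,0)}K\oplus P_1\xleftarrow{(1,z_1)}K\xrightarrow{(1,0)}\cdots\xrightarrow{(1,0)}K\oplus P_r\xleftarrow{(1,z_r)}K\to0 .$$
The terms $K$ sit on the edges. Cancelling $r$ pairs of copies of $K$ shows that the cellular complex is quasi-isomorphic to $M$.

It remains to deal with the unbounded coordinates of $z=z_i$. Put $P=P_i$ and $z^{(j)}=[t^{-j}z]$, taking integer parts of the coordinates. Then $z^{(0)}=z$, and $z^{(N)}=0$ for large $N$. Let $\kappa$ run over the generators of $K$, and let $p$ be the generator of $P$. Consider the bases
$$\beta_j=\{(\kappa,\ z\kappa-t^jz^{(j)}\kappa)\}\cup\{(0,t^jp)\}$$
of $K\oplus P$. They have the following properties.

* The face maps remain inclusions of bases. So are the map $(1,0)$ in the basis $\beta_0$ and the map $(1,z)$ in the basis $\beta_N$.
* The matrix expressing $\beta_{j+1}$ in terms of $\beta_j$ is $\begin{pmatrix}1&0\\ z^{(j)}-tz^{(j+1)}&t\end{pmatrix}$.
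* In the basis $\beta_j$, the off-diagonal part of the differential is $-[\partial,z^{(j)}]=-[\partial,z^{(j)}-t^{-j}z]$.

All these coordinates have bounded absolute value and bounded denominators, so they lie in a fixed finite set. Now replace the vertex $K\oplus P$ by a path of identity maps. Give its vertices the bases $\beta_0,\dots,\beta_N$, and give the edge $[j,j+1]$ the basis $\beta_{j+1}$. The resulting family has finite type.

**Step 2.** Put $n=b+1$. A *type* is a diagram on a cube $[0,1]^J$, $J\subseteq\{1,\dots,n\}$, using only the modules and matrices of Step 1. Types form a finite directed category $\mathcal Y$. A morphism out of a type is a face of its cube, and its target is the restriction to that face, translated to the origin. Giving each face the multidegree of its least corner makes $k\mathcal Y$ a $\mathbb Z^n$-graded algebra.

For a type $y$, let $M_y$ be the module on its top cell. For a $k\mathcal Y$-module $V$ put
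$$\Theta V=\bigoplus_yM_y\otimes V_y[\dim y],$$
with the cellular differential. This exact functor is given by a finite-dimensional bimodule in degrees $\ge0$.

A diagram $\mathcal G$ from Step 1 defines a graded $k\mathcal Y$-module $V$. Its basis is the set of cells of the box, sorted by type and graded by least corner. Clearly $\Theta V=|\mathcal G|$.

The faces of a cell $\sigma$ span a graded projective module $P_\sigma$, and $\operatorname{Hom}(P_\sigma,V)$ is one-dimensional in multidegree $0$. The bar resolution of $V$ by the $P_\sigma$ therefore identifies the multidegree-$0$ part of $\operatorname{RHom}(V,V)$ with the cohomology of the box, which is $k$.

Let $V_0\subset V$ be the simple projective module spanned by the origin. As a graded module it is independent of $\mathcal G$. We have shown that
$$\operatorname{RHom}(V,V)\to\operatorname{RHom}(V_0,V)\tag{1}$$
is a quasi-isomorphism in multidegree $0$.

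**Step 3.** We remove the other multidegrees. Let $H$ be a $\mathbb Z^n$-graded directed algebra, and let $\theta=t^{\deg_i}$ be the scaling automorphism for the $i$-th degree. Glue $H$ to $H$ along $H\oplus H_\theta$. A module over the gluing is a pair of $H$-modules, with one linear and one $\theta$-semilinear map between them.

A graded $H$-module $V$ gives the module $V'=(V,V,1,t^{\deg_i})$. By (F5), $\operatorname{RHom}(V',W')$ is the fibre of $1-t^{\deg_i}$ on $\operatorname{RHom}(V,W)$. Since $t$ is not a root of unity, this is naturally the part of $i$-th degree $0$, tensored with $k\oplus k[-1]$.

Apply this for $i=1,\dots,n$, starting from $k\mathcal Y$. We obtain a directed algebra $\tilde H$ and modules $\tilde V_0\subset\tilde V$ for which (1) is a quasi-isomorphism. Let $R$ be the gluing of $k$ to $\tilde H$ along $\tilde V_0$. By (F5), the triple $E=(k,\tilde V,\tilde V_0\to\tilde V)$ is exceptional. Define $\Theta$ on $R$-modules by restricting to one of the copies of $k\mathcal Y$. Then $\Theta E\simeq M$.

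In the special case, $n=2$ and $\Theta$ lies in degrees $\le3$. A composable chain of morphisms between distinct vertices has length at most $2$ in $k\mathcal Y$, at most $5$ in $R$, and at most $7$ in the gluing. It passes through $\Theta$ at most once. The bar complex and (F3) give dimension $\le7+3$. ∎

**Corollary 3.** *Let $\Gamma$ be a finite quiver with a vertex $o$. There is a cell algebra $R_\Gamma$ of dimension $\le11$, obtained by adding cells to $k\Gamma$, with $\chi_{R_\Gamma}=o\otimes o$. Every representation $M$ of $\Gamma$ with $M_o=k$ extends to an exceptional representation of $R_\Gamma$.*

*Proof.* Let $C$ be the path algebra with vertices $a,a^+$ and an arrow $\tau_a:a\to a^+$ for each vertex $a$ of $\Gamma$, and an arrow $f^+:a\to b^+$ for each arrow $f:a\to b$. Regard $M$ as a $C$-module with $\tau_a=1$. It has a resolution in $\mathcal M_1(C)$.

Apply Proposition 2. The triple $(E,M,\Theta E\xrightarrow{\sim}M)$ is exceptional by (F5). The minimal model of the gluing contains $C$ and has dimension $\le10$. Add the arrows $f$ and $2$-cells with boundaries $\tau_bf-f^+$. The added cochains form an acyclic complex. We thus obtain a cell algebra $R'\supset k\Gamma$ and an exceptional extension $E'$ of $M$.

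Let $N$ be the bimodule resolution of $R'$ modulo its generator for the vertex $o$. Then $\operatorname{RHom}(N\otimes_{R'}E',E')$ is the fibre of $\operatorname{RHom}(E',E')\to\operatorname{End}(E'_o)$, which is zero. By (F4), $R_\Gamma=T_{R'}N$ has the required properties. ∎

## 3. Universality in a range of degrees

**Proposition 4.** *For every $n\ge0$ there is a directed cell algebra $C_n$ with the following property. For every finite-dimensional dg algebra $\Lambda$ there is a functor $\Phi:D(\Lambda)\to D(C_n)$ such that:*

1. *at each vertex $a$, the complex $(\Phi X)_a$ is a sum of $n_a$ copies of the total complex of $X$, with $n_a$ independent of $X$;*
2. *for representations $X,Y$, the cone $J_n(X,Y)$ of $\operatorname{RHom}(X,Y)\to\operatorname{RHom}(\Phi X,\Phi Y)$ has cohomology in degrees $\ge n-1$.*

*Proof.* Take $C_0=0$. Given $C_n$, apply Proposition 2 with $b=n$, and let $C_{n+1}$ be the minimal model of the gluing of $R$ to $C_n$. This does not depend on $\Lambda$.

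Given $\Lambda$ and $\Phi$, truncate a semifree resolution of $\Phi\Lambda$. This gives $M\in\mathcal M_n(C_n)$ and a map $M\to\Phi\Lambda$ whose cone $Q$ has homology in degrees $>n$. Write $M\simeq\Theta E$ with $E$ exceptional, and define
$$\Phi'X=\bigl(E\otimes_kX,\ \Phi X,\ \Theta E\otimes_kX\to\Phi(\Lambda\otimes_kX)\to\Phi X\bigr).$$
Property 1 is clear. By (F5), $\operatorname{RHom}(\Phi'X,\Phi'Y)$ is the homotopy pullback of
$$\operatorname{Hom}_k(X,Y)\to\operatorname{RHom}(M\otimes X,\Phi Y)\leftarrow\operatorname{RHom}(\Phi X,\Phi Y).$$

Suppose first that $M$ is replaced by $\Phi\Lambda$. Since $\operatorname{Hom}_k(X,Y)=\operatorname{RHom}_\Lambda(\Lambda\otimes X,Y)$, the cone of the map from $\operatorname{RHom}(X,Y)$ to this pullback is the fibre of $J_n(X,Y)\to J_n(\Lambda\otimes X,Y)$. This fibre is $J_n(X',Y)$, where $X'=\operatorname{cone}(\Lambda\otimes X\to X)$.

Returning to $M$, we get a triangle
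$$J_n(X',Y)\to J_{n+1}(X,Y)\to\operatorname{RHom}(Q\otimes X,\Phi Y).$$
The homology of $X'$ lies in degrees $\ge1$, so the first term lies in degrees $\ge n$. The last term lies in degrees $>n$. ∎

## 4. Proof of Theorem C

Let $A$ be the $d$-skeleton of $C_{d+1}$, with vertex set $I$. It already gives the correct Ext groups below degree $d$. We will remove the excess in degree $d$ and then balance the Euler form, without raising the dimension.

We use new vertices $o,u,u'$, some auxiliary vertices, and some new $1$-cells called *constants*. Let $\Gamma$ be the quiver formed by $I$, the new vertices and all constants introduced below. It depends only on $A$.

### 4.1. A device for linear maps

Let $s=(s_\mu:a_\mu\to b_\mu)$ be a finite family of closed $q$-cells, with $1\le q<d$. Let $(a'_\nu,b'_\nu)$ be finitely many pairs of vertices. The *device* with these inputs and outputs consists of the following data, for each $\mu$ and $\nu$:

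* auxiliary vertices $\hat a_\mu,\hat b_\mu$, carrying constant loops $J'_\mu,J_\mu$ respectively;
* constants $\pi_\mu:\hat a_\mu\to a_\mu$, $\iota_\mu:b_\mu\to\hat b_\mu$, $g_{\nu\mu}:a'_\nu\to\hat a_\mu$ and $f_{\nu\mu}:\hat b_\mu\to b'_\nu$;
* a closed $q$-cell $y_\mu:\hat a_\mu\to\hat b_\mu$, and a $(q+1)$-cell with boundary $y_\mu-J_\mu y_\mu J'_\mu-\iota_\mu s_\mu\pi_\mu$.

The last two cells cancel in the Euler form. Put $\langle s\rangle_\nu=\sum_\mu f_{\nu\mu}y_\mu g_{\nu\mu}$.

Suppose we are given vector spaces $V_a$ and a linear map
$$\sigma:\bigoplus_\mu\operatorname{Hom}(V_{a_\mu},V_{b_\mu})\to\bigoplus_\nu\operatorname{Hom}(V_{a'_\nu},V_{b'_\nu}).$$
For large $N$ we can write $\sigma(s)_\nu=\sum_\mu f_{\nu\mu}(s_\mu\otimes1_N)g_{\nu\mu}$. Put $V_{a_\mu}\otimes k^N$ and $V_{b_\mu}\otimes k^N$ at the auxiliary vertices. Let $J$ be the nilpotent shift $e_l\mapsto e_{l+1}$, and $J'$ its transpose. Let $\iota,\pi$ be the inclusion of, and projection to, the first coordinate.

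The operator $y\mapsto y-JyJ'$ is invertible, and the unique solution of $y-JyJ'=\iota s\pi$ is $y=s\otimes1_N$. For this solution $\langle s\rangle=\sigma(s)$. We say that these values of the constants *implement* $\sigma$.

### 4.2. The algebra

Start with the union of $A$ and $R_\Gamma$ along the vertices $I$.

Form $A_1$ by adding:

* a $1$-cell $h:o\to o$;
* a $1$-cell $v:o\to\hat o$ and a $2$-cell with boundary $v-Jvh-v_0$, where $\hat o$ is auxiliary and $J,v_0$ are constants;
* a device with input the family $x$ of all $1$-cells of $A$, and output $(o,u)$;
* a $2$-cell with boundary $\langle x\rangle-cv$, where $c:\hat o\to u$ is a constant.

To form $A_2$, add a closed $(d-1)$-cell $s:o\to u'$, and a device with input $s$ and one output parallel to each $d$-cell $z$ of $A$. Then replace $\partial z$ by $\partial z+\langle s\rangle_z$. We still have $\partial^2=0$, because $\langle s\rangle_z$ is closed and $z$ occurs in no boundary. Setting the new cells to zero gives a morphism $A_2\to A_1$. Moreover,
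$$\chi_{A_2}=\chi_A-\sum_{a\in I}a\otimes a+o\otimes u+(-1)^{d-1}o\otimes u'.\tag{2}$$
This expression does not depend on $\Gamma$.

Write (2) as $\sum_\mu a_\mu\otimes b_\mu-\sum_\nu a'_\nu\otimes b'_\nu$. To form $U$, add $1$-cells $s'_\mu:a_\mu\to b_\mu$, a device with input $s'$ and outputs $(a'_\nu,b'_\nu)$, and $2$-cells with boundaries $\langle s'\rangle_\nu$. Then $U$ is balanced of dimension $\le d$.

### 4.3. The representations

Let $S$ and $X_1,\dots,X_m$ be given. Replacing $S$ by $S\times k[h]$ and adding a representation if necessary, we may assume $m\ge2$. Put $B_{ij}=\operatorname{RHom}_S(X_i,X_j)$. It has Euler characteristic $0$ and no cohomology above degree $d$.

Apply Lemma 1, then Proposition 4, and restrict to $A$. We obtain representations $W_i$ of $A$, all on the same vector spaces $V_a$. The complexes $\mathcal C_{ij}=\mathcal C_A(W_i,W_j)$ have the same underlying graded space $\mathcal C$, with differentials $\delta_{ij}$.

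The maps $B_{ij}\to\mathcal C_{ij}$ are bijective on $H^{<d}$ and injective on $H^d$. So the cokernel $Q_{ij}$ on $H^d$ has dimension
$$e=(-1)^d\sum_q(-1)^q\dim\mathcal C^q,$$
which is independent of $i,j$.

Let $x_i\in\mathcal C^1$ be the family of matrices defining $W_i$. On $\mathcal C^0$, the map $\delta_{ij}$ is injective for $i\ne j$ and has kernel $k$ for $i=j$. In particular $\dim\mathcal C^1\ge\dim\mathcal C^0$. Choose distinct $\lambda_i\in k$ and a polynomial $x(h)\in\mathcal C^1[h]$ with
$$x(\lambda_i)=x_i,\qquad x'(\lambda_i)\notin\delta_{ii}\mathcal C^0.$$
Put $\Delta_{ii}=x'(\lambda_i)$, and $\Delta_{ij}=(x_j-x_i)/(\lambda_j-\lambda_i)$ for $i\ne j$. Since $\delta_{ij}(1)=x_j-x_i$, every space
$$T_{ij}=\delta_{ij}\mathcal C^0+k\Delta_{ij}$$
has dimension $\dim\mathcal C^0$.

Take $V_o=k$, $\dim V_u=\dim\mathcal C^0$ and $\dim V_{u'}=e$. Choose linear maps as follows:

* $\sigma_1:\mathcal C^1\to V_u$, bijective on every $T_{ij}$;
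* $\sigma_2:V_{u'}\to\mathcal C^d$, inducing a bijection onto every $Q_{ij}$;
* $\sigma_3$, a bijection from the input space to the output space of the third device.

Generic $\sigma_1,\sigma_2$ work because $k$ is infinite. The map $\sigma_3$ exists because (2) evaluates to zero on our dimension vector.

Choose the constants of the three devices to implement $\sigma_1,\sigma_2,\sigma_3$. Choose a nilpotent shift $J$ and a vector $v_0$ so that $v-Jvh=v_0$ has the solution $v(h)=(1,h,\dots,h^N)^T$. For large $N$, choose $c$ with $cv(h)=\sigma_1(x(h))$.

By Corollary 3, these constants extend to an exceptional representation $E$ of $R_\Gamma$. Extend each $W_i$ to a representation $\tilde W_i$ of $U$ by using $E$ and setting $h=\lambda_i$, $v=v(\lambda_i)$ and $s'=0$. On the $1$-cells of the devices use the solutions from §4.1. The same data define representations of $A_1$ and $A_2$.

### 4.4. Comparison of RHom complexes

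**Restriction from $A_1$ to $A$ is a quasi-isomorphism on $\operatorname{RHom}(\tilde W_i,\tilde W_j)$.** The complex $\mathcal C_{A_1}(\tilde W_i,\tilde W_j)$ surjects onto $\mathcal C_{R_\Gamma}(E,E)$. Since $E$ is exceptional, we may replace it by the preimage of $k\cdot\mathrm{id}$.

Denote the value of a cochain on a cell by a dot. The linearized equations for $\dot y$ and $\dot v$ have unique solutions: $\dot y=\dot x\otimes1$, and $\dot v$ is $\dot h$ times the divided difference of $v(h)$ at $\lambda_i,\lambda_j$. Eliminating these acyclic pairs leaves
$$k\longrightarrow\mathcal C^1\oplus k\longrightarrow\mathcal C^2\oplus V_u\longrightarrow\mathcal C^3\longrightarrow\cdots,$$
where
$$1\mapsto(x_j-x_i,\ \lambda_j-\lambda_i),\qquad(\dot x,\dot h)\mapsto\bigl(\delta_{ij}\dot x,\ \sigma_1(\dot x-\Delta_{ij}\dot h)\bigr).$$
Restriction to $A$ maps the subcomplex $[k\to\delta_{ij}\mathcal C^0\oplus k\to V_u]$ to the subcomplex $[\mathcal C^0\to\delta_{ij}\mathcal C^0]$, and is the identity on the quotients. By the choice of $\sigma_1$, both subcomplexes are acyclic for $i\ne j$. For $i=j$, both have cohomology $k\cdot\mathrm{id}$. This proves the assertion.

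**Passing to $A_2$ removes exactly $Q_{ij}$.** The morphism $A_2\to A_1$ induces an inclusion $\mathcal C_{A_1}\subset\mathcal C_{A_2}$. The quotient has cohomology $V_{u'}$, in degree $d-1$. The connecting map to $H^d\mathcal C_{A_1}=H^d\mathcal C_{ij}$ is $\pm\sigma_2$. It is injective, and its image is complementary to $H^dB_{ij}$. Therefore the composite
$$B_{ij}\to\mathcal C_{ij}\xleftarrow{\ \sim\ }\mathcal C_{A_1}(\tilde W_i,\tilde W_j)\to\mathcal C_{A_2}(\tilde W_i,\tilde W_j)$$
is bijective on cohomology.

**Restriction from $U$ to $A_2$ is a quasi-isomorphism.** Its kernel on cochains is acyclic, because $\sigma_3$ is bijective.

All these maps are induced by functors. So the dg categories on the objects $X_i$ and on the objects $\tilde W_i\in D_{fd}(U)$ are quasi-equivalent. Passing to thick closures proves Theorem C. ∎

## 5. A shrinking endofunctor

**Lemma 5.** *Let $d\ge3$. After forgetting its vertex idempotents, a balanced cell algebra of dimension $\le d$ is quasi-isomorphic to a one-vertex cell algebra of dimension $\le d$.*

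*Proof.* Let there be $m$ vertices. At each vertex add a trivial pair consisting of a loop $h_a$ and a $2$-cell. The vertices and these loops generate
$$A_0=k[h]^m=k[e,h]/(f(e)),$$
where $f$ is a product of $m$ distinct linear factors.

The remaining cells have total Euler form zero. By adding trivial pairs successively for $q=1,\dots,d-1$, we make the number of remaining $q$-cells $a\to b$ independent of $(a,b)$. The same then holds for $q=d$. A full set of $m^2$ cells $x_{ab}$ amounts to one free generator $\sum x_{ab}$ over $k$. By (F2), it suffices to find a one-vertex model of $A_0$ of dimension $3$.

The algebra $P=k[e,h]$ has a one-vertex model of dimension $2$. The kernel of multiplication $A_0\otimes A_0\to A_0$ is generated by a nonzerodivisor $\omega$. It equals $h\otimes1-1\otimes h$ on the diagonal factors and $1$ on the others. Lift $\omega$ to $\sum\omega'\otimes\omega''\in P\otimes P$ with $\sum\omega'\omega''=0$. Put
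$$\tilde A=P\langle r,z\rangle,\qquad\partial r=f(e),\qquad\partial z=\sum\omega'r\omega''.$$
Then $H_0\tilde A=A_0$.

The complex $A_0\otimes^{\mathbf L}_{\tilde A}A_0$ is the cone of a map from $[A_0\otimes A_0\xrightarrow{\omega}A_0\otimes A_0]\simeq A_0[1]$ to $A_0\otimes^{\mathbf L}_PA_0$. This map identifies $A_0$ with $\operatorname{Tor}_1^P(A_0,A_0)=(f)/(f^2)$, the only higher Tor. So $A_0\otimes^{\mathbf L}_{\tilde A}A_0\simeq A_0$.

Hence the fibre $K$ of $\tilde A\to A_0$ satisfies $K\otimes^{\mathbf L}_{\tilde A}A_0=0$. The lowest nonzero homology of $K$ would survive in this tensor product, so $K=0$. ∎

**Proposition 6.** *Let $U$ be as in Theorem C. There are a directed cell algebra $C$ of dimension $\le d$, a fully faithful functor $\jmath:D_{fd}(U)\to D_{fd}(C)$, and finitely many $\phi_i\in\mathcal M_2(C)$ whose classes generate $K_0(\operatorname{per}C)$, such that $\operatorname{RHom}(\phi_i,\jmath Z)=0$ for all $Z$.*

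*Proof.* For each vertex $a$ of $U$, add a vertex $a'$, a closed $2$-cell $u_a:a\to a'$, a $1$-cell $y_a:a'\to a'$, and a $3$-cell with boundary $y_au_a$. The result $U_1$ is balanced.

Extend a dg $U$-module $Z$ by $Z_{a'}=Z_a[1]$. Let $u_a$ act by the shift isomorphism, and let the other new arrows act by zero. The four new terms in (F1) cancel in pairs, so this extension functor is fully faithful.

Let $e$ and $e'$ be the sums of the old and new vertex idempotents, and put $u=\sum u_a$. Let $\phi$ be free over the whole algebra $U_1$ on generators $g_0,g_1,g_2$ of degrees $0,1,2$, with
$$\partial g_1=e'g_0,\qquad\partial g_2=eg_1+ug_0 .$$
Up to shift, $\operatorname{RHom}(\phi,Z)$ is the cone of $u:eZ\to e'Z$. It vanishes on the extended modules.

By Lemma 5, replace $U_1$ by a one-vertex model $U_2$ of dimension $\le d$, and lift $\phi$ by (F2). Its differential involves only the $2$-skeleton.

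Take the minimal model of a window of the $(d-1)$-skeleton of $U_2$, with vertices $0,\dots,L$. It has dimension $\le d$ by Lemma 1. For large $L$, the module $\phi$ lifts to this model, and the boundary of each $d$-cell of $U_2$ lifts, up to a boundary, to a cycle from $0$ to $L$. Attach one $d$-cell along each of these cycles. This gives a directed cell algebra $C$ of dimension $\le d$ and a morphism $C\to U_2$.

Restriction along $C\to U_2$ is fully faithful. This follows from Lemma 1, since the attached $d$-cells contribute identical terms to the two complexes (F1). Let $\jmath$ be the resulting embedding of $D_{fd}(U)$.

For the $\phi_i$, take the lift of $\phi$ and the cones of the maps $Ce_{i+1}\to Ce_i$ representing the empty path. All are left orthogonal to the image of $\jmath$. The cones give the differences $[Ce_i]-[Ce_{i+1}]$, and the class of the lift of $\phi$ has coefficient sum $1$. So these classes generate $K_0$. ∎

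**Lemma 7.** *Let $C$ be a directed cell algebra, and let $\phi_i\in\mathcal M_b(C)$ generate $K_0(\operatorname{per}C)$. There are a balanced cell algebra $S$ of dimension $\le\max(\dim C,b+2)$ and a surjection $S\to C$, bijective on vertices, whose restriction functor $\rho$ satisfies*
$$\operatorname{RHom}_C(Y,Z)\xrightarrow{\sim}\operatorname{RHom}_S(\rho Y,\rho Z)$$
*for all $Y$, whenever $\operatorname{RHom}(\phi_i,Z)=0$ for all $i$.*

*Proof.* Write $\chi_C=\sum_aa\otimes[\psi_a]$, where each $\psi_a$ is a direct sum of modules $\phi_i$ and $\phi_i[1]$. Put $N=\bigoplus_a\psi_a\otimes e_aC$ and $S=T_CN$. Then $\chi_S=0$. Also $N\otimes_CY=\bigoplus_a\psi_a\otimes Y_a$ is left orthogonal to $Z$. Apply (F4). ∎

Call an endofunctor $G$ *shrinking* if the following hold for all large $n$:

* **(a)** the map $\operatorname{Hom}(Y,G^nZ)\to\operatorname{Hom}(GY,G^{n+1}Z)$ is bijective for all $Y,Z$;
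* **(b)** the images of $G^n$ and $G^{n+1}$ generate different thick subcategories.

**Proposition 8.** *For the algebra $C$ of Proposition 6, the category $D_{fd}(C)$ has a shrinking endofunctor.*

*Proof.* Take $S$ and $\rho$ from Lemma 7. Let $\mathcal T\subset D(S)$ be the thick subcategory generated by the simple $C$-modules. It is the thick closure of $\rho D_{fd}(C)$. Since $S$ is balanced of dimension $\le d$, Theorem C gives a fully faithful functor $\Psi$ in the chain
$$\mathcal T\xrightarrow{\ \Psi\ }D_{fd}(U)\xrightarrow{\ \jmath\ }D_{fd}(C)\xrightarrow{\ \rho\ }\mathcal T.\tag{3}$$
Put $G=\jmath\Psi\rho$. Lemma 7 gives (a) for $n\ge1$, and shows that $\rho\jmath$ is fully faithful.

Thus $\Xi=\rho\jmath\Psi$ is a fully faithful endofunctor of $\mathcal T$. The $\phi_i$ generate $K_0$, so objects in the image of $\jmath$ have Euler characteristic zero at every vertex. Hence the image of $\Xi$ contains no simple $C$-module, and $\Xi$ is not essentially surjective.

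Since $\mathcal T$ is idempotent complete, the thick closure of the image of $G^n$ is $\jmath\Psi\,\Xi^{n-1}(\mathcal T)$. These subcategories decrease strictly, which gives (b). ∎

## 6. Proof of Theorem A

Shifts of shrinking functors are shrinking. Also, if $\iota$ is fully faithful with left adjoint $\pi$ and $G$ is shrinking, then so is $\iota G\pi$. This follows from adjunction and the isomorphism $(\iota G\pi)^n\cong\iota G^n\pi$.

For an ordinary directed algebra $D$, let $D^{(l)}$ be the directed algebra whose modules are complexes $Y_l\to\dots\to Y_0$ of $D$-modules. Thus $D^{(l)}=D\otimes k^{(l)}$. We call the indices $0,\dots,l$ *positions*.

Placing a module at position $0$ defines $\iota_0:D^b(D)\to D^b(D^{(l)})$. Its left adjoint is the derived functor of $H_0$. Checking on projectives shows that this adjoint is the total complex functor $\operatorname{Tot}$. Since $\operatorname{Tot}\iota_0=\mathrm{id}$, the functor $\iota_0$ is fully faithful.

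**Lemma 9.** *For every directed $C$, the category $D_{fd}(C)$ embeds fully faithfully in $D^b(D)$ for some ordinary directed algebra $D$.*

*Proof.* Removing the first vertex presents $C$ as the gluing of $k$ to a smaller directed algebra. By induction and (F5), we may assume that the smaller algebra is an ordinary algebra $D'$, and that the gluing is along a bounded complex $M$.

Shifting $M$ does not change the derived category of the gluing. So we may assume $M=\operatorname{Tot}\tilde M$ for a $D'^{(l)}$-module $\tilde M$. Let $D$ be the gluing of $k$ to $D'^{(l)}$ along $\tilde M$. By adjunction and (F5), the functor
$$(V,Y,M\otimes V\to Y)\mapsto(V,\iota_0Y,\tilde M\otimes V\to\iota_0Y)$$
is fully faithful. ∎

**Lemma 10.** *There are an ordinary directed algebra $\Lambda$ and an ordinary finite-dimensional bimodule $X$ such that $\operatorname{RHom}_\Lambda(X,-)$ is shrinking on $D^b(\Lambda)$.*

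*Proof.* By Proposition 8, Lemma 9 and (F3), some ordinary directed algebra $D$ has a shrinking functor $G=\operatorname{RHom}_D(K,-)$. After a shift, the bimodule complex $K$ has finite-dimensional homology in degrees $0,\dots,r$, with $r\ge1$.

Put $\Lambda=D^{(2r)}$. Let $\Sigma$ be the one-dimensional $k^{(2r)}$-bimodule at position $2r$ on the left and position $0$ on the right. Then
$$G_0=\operatorname{RHom}_\Lambda(K\otimes\Sigma,-)\cong\iota_0\,G\operatorname{Tot}[-2r]$$
is shrinking.

Let $P$ be the minimal projective bimodule resolution of $K\otimes\Sigma$. Its term $P_j$ is a sum of bimodules $\Lambda e\otimes e'\Lambda$, with $e$ at a position $\ge2r-j$ and $e'$ at a position $\le j$. We have $P/P_{<r}\simeq X[r]$ for an ordinary bimodule $X$. This gives a triangle of functors
$$G_1\to G_0\to H,\qquad G_1=\operatorname{RHom}(X[r],-),\quad H=\operatorname{RHom}(P_{<r},-).$$

The object $HY$ is built from objects $(e'\Lambda)^*\otimes eY$, with $e$ at a position $>r$ and $e'$ at a position $b<r$. Here $*$ denotes the $k$-dual. The injective module $(e'\Lambda)^*$ is an identity complex at positions $b+1,b$. Consequently:

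* $\operatorname{Tot}HY=0$;
* $HY$, and therefore $G_1Y$, is supported at positions $\le r$;
* $H$ kills every object supported at positions $\le r$.

It follows that $G_1^2\cong G_0G_1\cong G_0^2$, and that $G_1^n\cong G_0^n$ for $n\ge2$. So $G_1$ satisfies (b).

Let $Z$ lie in the image of $G_0^n$, with $n$ large. Then $G_1Z\cong G_0Z$. Also $\operatorname{RHom}(HY,G_0Z)=0$, since $\operatorname{Tot}HY=0$. By naturality, the map $\operatorname{Hom}(Y,Z)\to\operatorname{Hom}(G_1Y,G_1Z)$ is identified with the composite of bijections
$$\operatorname{Hom}(Y,Z)\to\operatorname{Hom}(G_0Y,G_0Z)\to\operatorname{Hom}(G_1Y,G_0Z).$$
So $G_1$ satisfies (a). ∎

**Proposition 11.** *The trivial extension $A=\Lambda\ltimes X$ satisfies $\operatorname{id}A_A<\infty$ and $\operatorname{id}{}_AA=\infty$.*

*Proof.* Put $F=X\otimes^{\mathbf L}_\Lambda-$ and $G=\operatorname{RHom}_\Lambda(X,-)$. Regard $\Lambda$-complexes as $A$-complexes through $A\to\Lambda$. For $N\in D^b(\Lambda)$ there are triangles
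$$FN\to A\otimes^{\mathbf L}_\Lambda N\to N,\qquad N\to\operatorname{RHom}_\Lambda(A,N)\to GN.\tag{4}$$
Since $\Lambda$ has finite global dimension, the first middle term is perfect over $A$, and the second has finite injective dimension over $A$.

*The right side.* We show that the left module $A^*=X^*\oplus\Lambda^*$ is perfect. Note that $X^*=G\Lambda^*$. The natural map $A\otimes^{\mathbf L}_\Lambda X^*\to A^*$ is the identity on the quotients $X^*$. On the submodules it is the counit $FG\Lambda^*\to\Lambda^*$. So its cone is the cone $K$ of this counit.

Condition (a) says that $\operatorname{RHom}(K,G^nZ)=0$ for large $n$ and all $Z$. Hence $F^nK=0$. By the first triangle in (4), an object $N$ is perfect over $A$ whenever $FN$ is. So $K$ is perfect, and therefore so is $A^*$.

*The left side.* Dually, the natural map $A\to\operatorname{RHom}_\Lambda(A,X)$ has cone
$$K'=\operatorname{cone}(\Lambda\to GX).$$
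Let $h(-)$ denote the total dimension of cohomology, and put $\mathsf R=\operatorname{RHom}_A(\Lambda,-)$. Suppose that $\operatorname{id}{}_AA<\infty$. Then $h(\mathsf RK')<\infty$.

Applying $\mathsf R$ to the second triangle in (4) gives a triangle $\mathsf RN\to N\to\mathsf RGN$. Its first map is split by $N=\operatorname{Hom}_A(\Lambda,N)\to\mathsf RN$. Thus
$$h(\mathsf RN)=h(N)+h(\mathsf RGN).$$
It follows that $\sum_nh(G^nK')<\infty$, so $G^nK'=0$ for large $n$. Then $G^n\Lambda\cong G^{n+1}X$. Since $\Lambda$ generates $D^b(\Lambda)$, this contradicts (b). ∎

**Arbitrary fields.** Self-injective dimensions of finite-dimensional algebras are unchanged by field extension. So the example over $\mathbb Q$ covers characteristic $0$.

Now take the example over $\mathbb F_p(t)$. Clear denominators in $A$ and in a finite projective resolution of the left module $A^*$. Localizing at a suitable prime gives an order $\mathcal A$ over a discrete valuation ring with finite residue field, such that $\mathcal A^*$ has finite projective dimension on the left. The same then holds for $\bar A^*$ over the special fibre $\bar A$.

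Suppose $\bar A^*$ had finite projective dimension on the right. A high syzygy $M$ of the right module $\mathcal A^*$ would then be a lattice with projective reduction. Nakayama's lemma, applied to $\operatorname{Ext}^1_{\mathcal A}(M,\Omega M)$, would show that $M$ is projective. This contradicts Proposition 11.

So $\bar A$ is an example, finite-dimensional over $\mathbb F_p$. Extending scalars covers characteristic $p$ and proves Theorem A. ∎

## 7. Proof of Theorem B

We use two published results.

* **Krah [Kr].** The blow-up $Y$ of $\mathbb P^2_{\mathbb C}$ at ten general points has an exceptional collection of $13=\operatorname{rank}K_0(Y)$ line bundles that is not full.
* **Orlov [Or, Theorem 5.8].** A proper pretriangulated dg category with a full exceptional collection embeds fully faithfully in the derived category of a smooth projective variety.

Work over $k=\mathbb Q$, choosing the ten points rational. Let $\mathcal P\ne0$ be the right orthogonal of Krah's collection. It is smooth and proper.

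The surface $Y$ also has a full exceptional collection. After shifting its members, we get $D^b(Y)\simeq D_{fd}(C')$ for a directed cell algebra $C'$. Suitable shifts of Krah's line bundles lie in some $\mathcal M_b(C')$. They generate $K_0$, because their Gram matrix is unimodular. By Lemma 7, $\mathcal P$ embeds in the thick subcategory $\mathcal T'$ generated by finitely many one-dimensional representations of a balanced cell algebra $S'$.

Choose $d\ge\max(11,\dim S')$, and construct $U$, $C$, $S$ and $\mathcal T$ as in (3). Theorem C, applied to $S\times S'$, gives fully faithful functors
$$\mathcal T\times\mathcal P\hookrightarrow\mathcal T\times\mathcal T'\hookrightarrow D_{fd}(U)\xrightarrow{\ \rho\jmath\ }\mathcal T.$$
Iterating this embedding produces mutually orthogonal copies $\mathcal P_1,\mathcal P_2,\dots$ of $\mathcal P$ in $\mathcal T$.

By (3) and Orlov's theorem, $\mathcal T$ embeds in $D^b(Z)$ for a smooth projective variety $Z$. Each $\mathcal P_1\oplus\dots\oplus\mathcal P_n$ is smooth and proper, and hence admissible. These subcategories form a strictly increasing chain. Extending scalars to $\mathbb C$ proves Theorem B. ∎

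## References

[AR] M. Auslander, I. Reiten, *Applications of contravariantly finite subcategories*, Adv. Math. 86 (1991), 111–152.

[ARS] M. Auslander, I. Reiten, S. Smalø, *Representation Theory of Artin Algebras*, Cambridge University Press, 1995.

[Be] A. Beligiannis, *Cohen–Macaulay modules, (co)torsion pairs and virtually Gorenstein algebras*, J. Algebra 288 (2005), 137–211.

[CL] X.-W. Chen, J. Le, *Deriving Milnor's theorem on pullback rings*, arXiv:2004.05899.

[CS] A. Canonaco, P. Stellari, *Fourier–Mukai functors: a survey*, arXiv:1109.3083.

[Ef] A. Efimov, *Wall finiteness obstruction for DG categories*, preprint, 2023.

[Kr] J. Krah, *A phantom on a rational surface*, Invent. Math. 235 (2024).

[Ku] A. Kuznetsov, *Hochschild homology and semiorthogonal decompositions*, arXiv:0904.4330.

[Li] W. Li, *On a proof of the Gorenstein Symmetry Conjecture*, arXiv:2607.28011.

[MXY] S. Ma, Y. Xiong, S. Yang, *Echoes of phantoms on rational surfaces*, arXiv:2608.11796.

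[MY] H. Minamoto, K. Yamaura, *Homological dimension formulas for trivial extension algebras*, arXiv:1710.01469.

[NRS] A. Neeman, A. Ranicki, A. Schofield, *Representations of algebras as universal localizations*, Math. Proc. Cambridge Philos. Soc. 136 (2004).

[O1] OpenAI, *An algebra of infinite little finitistic dimension*, preprint, 2026, github.com/openai/math.

[O2] OpenAI, *A counterexample to Tachikawa's second conjecture*, preprint, 2026, github.com/openai/math.

[Or] D. Orlov, *Smooth and proper noncommutative schemes and gluing of DG categories*, Adv. Math. 302 (2016), 59–105.

[Sh] L. Shaul, *Gorenstein symmetry can fail for noetherian rings*, arXiv:2611.32871.
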